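\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\ls}{\lesssim}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dd}{\mathsf d}
\newcommand{\pp}{\mathfrak p}
\newcommand{\rr}{\mathfrak r}
\newcommand{\ft}{\mathfrak t}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\na}{\mathsf a}
\newcommand{\nb}{\mathsf b}
\newcommand{\tk}{\tilde\kappa}
\title{Chemical distance, resistance and pivotal edges\\ in six-dimensional critical percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We find the asymptotic distribution of the chemical distance, the effective resistance and the number of pivotal edges for sufficiently spread-out critical percolation on $\mathbb Z^6$. In high dimensions these metrics are asymptotically constant multiples of one another. At the upper critical dimension we show that they separate: at distance $r$ their orders are $r^2(\log r)^{-1/6}$, $r^2(\log r)^{-4/21}$ and $r^2(\log r)^{-5/21}$. After these normalizations, and averaging over the endpoint, they converge jointly to the same Brownian hitting time. We deduce that random walk crosses a large near-critical cluster of length scale $r$ in time $r^6(\log r)^{-2/3}$.

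The proofs follow the clusters as they coalesce. They rest on a law of large numbers for the closed edges between two clusters, and on an evaluation of the rate at which new cycles shorten each metric.
\end{abstract}

\section{Introduction}
A percolation cluster carries three natural metrics. For connected vertices $x,y$, let $P(x,y)$ be the number of pivotal edges for their connection, $R(x,y)$ the effective resistance with unit edge resistances, and $D(x,y)$ the chemical (graph) distance. Always $P\le R\le D$.

In high dimensions, Kozma and Nachmias \cite{KN} determined the growth of these metrics and proved the Alexander--Orbach conjecture. Chatterjee, Chinmay, Hanson and Sosoe \cite{CCHS} found their limiting law. Conditionally on $0\lra x$, constant multiples of $P/|x|^2$, $R/|x|^2$ and $D/|x|^2$ all converge to the time at which a conditioned Brownian motion hits a unit vector. The reason is that a long connection is a chain of pivotal edges and small bubbles, so each metric is a sum of local terms.

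This explanation fails in dimension six. Bubbles of all scales contribute, and the three metrics measure a bubble differently. Field theory predicts a different logarithmic correction for each metric \cite{SJ}, in addition to the corrections for the susceptibility and correlation length \cite{EGG}. We prove these predictions for spread-out models.

\subsection{Main Results}
We consider Bernoulli bond percolation on $\mathbb Z^6$ with edges $\{x,y\}$, $0<\|x-y\|_\infty\le L$. Given constants $a_P,a_R,a_D$, put
\[
\mathbf d_r(x)=\Big(\frac{P(0,x)}{a_Pr^2(\log r)^{-5/21}},\ \frac{R(0,x)}{a_Rr^2(\log r)^{-4/21}},\ \frac{D(0,x)}{a_Dr^2(\log r)^{-1/6}}\Big).
\]
Let $\mathbf T$ have density $\frac14t^{-3}e^{-1/2t}$ on $(0,\infty)$. This is the six-dimensional case of the hitting time in \cite{CCHS}.

\begin{theorem}\label{thm:crit}
There is $L_0$ such that for each $L\ge L_0$ there are positive constants $\mathbf c,a_P,a_R,a_D$ with the following property. For $\varphi$ continuous with compact support and $F$ bounded and continuous,
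\[
\lim_{r\to\infty}\frac{\sum_x\varphi(x/r)\,\E_{p_c}[F(\mathbf d_r(x));0\lra x]}{r^2(\log r)^{1/21}}
=\mathbf c\int_{\mathbb R^6}\frac{\varphi(y)}{|y|^4}\,\E F\big(|y|^2\mathbf T,|y|^2\mathbf T,|y|^2\mathbf T\big)\,dy .
\]
\end{theorem}

We derive this from a near-critical statement. Let $C(0)$ be the cluster of the origin. Put $\chi=\E_p|C(0)|$, and let $\xi^2$ be $(12\chi)^{-1}\sum_x|x|^2\Pp_p(0\lra x)$ plus an inessential constant fixed in \eqref{eq:run}. Let $\widehat\Pp_p$ be the law $\chi^{-1}\mathbf 1_{0\lra x}\Pp_p(d\omega)$ of a configuration and a point $x$.

\begin{theorem}\label{thm:sub}
Let $L\ge L_0$ and $p\uparrow p_c$.

(a) There are positive constants $c_1,c_2,c_3$ such that
\[
\chi\sim c_1\frac{|\log(p_c-p)|^{2/7}}{p_c-p},\qquad \xi^2\sim c_2\chi(\log\chi)^{-1/21},\qquad \E_p|C(0)|^2\sim c_3\chi^3(\log\chi)^{-4/7}.
\]

(b) Under $\widehat\Pp_p$, the vector $(x/\xi,\mathbf d_\xi(x))$ converges in distribution to $(B_S,S,S,S)$. Here $B$ is a standard Brownian motion and $S$ is an independent exponential variable with mean $2$.
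\end{theorem}

{\bf Remark 1.} Unlike the theorem of \cite{CCHS}, Theorem \ref{thm:crit} is averaged over the endpoint. We do not prove a pointwise version, and we do not treat the nearest-neighbor lattice.

{\bf Remark 2.} Consider a cycle of unit length whose two arcs have lengths $x$ and $1-x$. The distance across it is $f(x)=0$ for $P$, $x(1-x)$ for $R$, and $\min(x,1-x)$ for $D$. The proof shows that the exponent of the logarithm is $-\frac5{21}+\frac27\int_0^1f$.

\subsection{Application: random walk on the cluster}
\begin{corollary}\label{cor:walk}
Let $L\ge L_0$, and let $\mathcal T$ be the expected commute time between $0$ and $x$ for simple random walk on $C(0)$. Under $\widehat\Pp_p$, as $p\uparrow p_c$, the ratios
\[
\frac{\mathcal T}{\xi^6(\log\xi)^{-2/3}}\qquad\text{and}\qquad\frac{\mathcal T}{|C(0)|^{3/2}(\log|C(0)|)^{1/21}}
\]
are tight in $(0,\infty)$.
\end{corollary}
Thus the Alexander--Orbach scaling of time against volume holds in dimension six, with a logarithmic correction.

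\subsection{Related Work}
Above six dimensions, the metric scaling limit of clusters was obtained in \cite{BRH}; see also \cite{CCFK}. At an upper critical dimension, Hutchcroft \cite{H} computed logarithmic corrections for long-range percolation with $d=3\alpha<6$. Gao \cite{Gao} treated the one-arm probability of the six-dimensional metric-graph loop soup. The exponents of those models differ from ours. We know of no published proof of Theorem \ref{thm:sub}(a), so we include one.

Several ideas are borrowed. Differential equations for the moments of coalescing clusters, expanded to second order, are the method of \cite{H}. There the added edges are long, so adjacent clusters are nearly independent. Decomposing connections into clusters at a smaller parameter is the basis of \cite{BR,DMPS}. Second moment comparisons for the number of closed edges between clusters appear in \cite{BBN,BN}, on finite graphs. The idea that different metrics become proportional along a long connection comes from \cite{CCHS,BRH}.

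\subsection{Outline of the proof}
We open edges in continuous time. Two clusters merge at a rate equal to the number of closed edges between them. We show that this number is close to a multiple of a version smoothed over a large scale. The multiple accounts for all short-range avoidance between clusters, and after smoothing the BK inequality is asymptotically sharp.

Section \ref{sec:pre} sets up an induction, and Section \ref{sec:mom} derives first-order estimates. Section \ref{sec:lln} proves the law of large numbers by showing that its error contracts under coalescence. Section \ref{sec:second} computes second-order terms, closes the induction and proves Theorem \ref{thm:sub}(a).

Section \ref{sec:add} treats the metrics. Mergers act on all three in the same way, so their ratios change only when an edge closes a cycle. We compute the rate of this change. Section \ref{sec:lim} finishes the proofs.

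\section{Preliminaries}\label{sec:pre}
\subsection{Definitions and basic estimates}
Let $\Omega=(2L+1)^6-1$, $J(x)=\Omega^{-1}\mathbf 1_{0<\|x\|_\infty\le L}$ and $\varsigma^2=\sum|x|^2J(x)$. Give each edge a Poisson clock of rate $1/\Omega$, and open the edge at the first ring. At time $t$ this is percolation with $p=1-e^{-t/\Omega}$. Unmarked quantities refer to the current time $t<t_c$.

When an earlier time $s$ is in use, we put $\delta=t-s$. Clusters at time $s$ are called \emph{blobs}, and edges that ring in $(s,t]$ are called \emph{sprinkled}.

For a tuple $X$, let $T(X)$ be the probability that its points are connected. Put
\[
G(x)=T(0x),\quad \Theta(x)=\sum_yT(0xy),\quad \chi_n=\E|C(0)|^n,\quad m_q=\sum_x|x|^qG(x).
\]
For a function of a tuple, $\|\cdot\|$ is the $\ell^1$ norm modulo translations. Momentum integrals are over $[-\pi,\pi]^6$ against $dk/(2\pi)^6$. Recall that $\hat G\ge0$.

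We use the following standard facts \cite{AN,G}: the Harris and BK inequalities; $\chi<\infty$ for $t<t_c$ and $\chi\uparrow\infty$ as $t\uparrow t_c$; and the tree-graph bounds
\[
\Theta\le\chi\,G*G,\qquad \chi_n\le C_n\chi^{2n-1},\qquad \Pp(|C(0)|\ge n)\le2e^{-n/2\chi^2}\quad(n>\chi^2).
\]
Marking $i$ vertices on a geodesic and applying BK gives $\sum_x\E[\binom{D(0,x)}i;0\lra x]\le\chi^{i+1}$. Hence
\begin{equation}\label{eq:Dtail}
\sum_x\E\big[(1+\tfrac1{2\chi})^{D(0,x)};0\lra x\big]\le2\chi .
\end{equation}

Write $\Pp(X|Y)$ for the probability that $X$ and $Y$ are each connected, in different clusters, and similarly for three tuples. Put
\[
H(X;Y)=T(X)T(Y)-\Pp(X|Y).
\]
Given a cluster $A$, the rest of the configuration is percolation off $A$. Say that $X$ is \emph{cut} by $A$ if, in an independent copy, $X$ is connected but is not connected off $A$. Then $H(X;Y)$ is the probability that $Y$ is connected and its cluster cuts $X$. Write $X\circ Y$ for disjoint connection. The BK and Harris inequalities give
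\begin{equation}\label{eq:Hbasic}
\Pp(X\circ Y,\ X\cup Y\text{ connected})\le H(X;Y)\le T(X\cup Y).
\end{equation}

A \emph{split} is a partition into two nonempty parts. The probability that $z$ lies on an open tree with leaves in $X$ that connects $X$ is at most
\[
T^z(X):=\sum_{\text{splits }\{X_1,X_2\}}T(X_1z)T(zX_2).
\]
So $A$ cuts $X$ with probability at most $\sum_{z\in A}T^z(X)$. In particular, for any kernel $j\ge0$,
\begin{equation}\label{eq:AN}
\sum_{b,x,y}j(b)H(0x;by)\le\chi^2(G*G*G*j)(0).
\end{equation}

\subsection{Contacts and the induction hypothesis}
Fix a smooth radial function $\phi\ge0$, supported in the unit ball and positive on the closed ball of radius $1/2$. For $\rho>L$ let $j_\rho$ be the probability kernel proportional to $\phi(\cdot/\rho)$, and let $j_L=J$. For distinct clusters put
\[
e_\rho(C,C')=\sum_{a\in C,\,b\in C'}j_\rho(a-b),\qquad e=e_L,\qquad m(C,C')=|C||C'|.
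\]
Let $\la F\ra$ be the sum of $F(C,C')\,\Pp(C,C'\text{ are distinct clusters})$ over ordered pairs modulo translations. Put $Q_\rho=\la e_\rho m\ra$. Then $Q_\rho\le\chi^2$, and $\chi'=Q_L$ by Russo's formula. The error in our law of large numbers is
\[
\eps(t,\ell)=\chi^{-2}\la|e-\gamma e_\ell|\,m\ra,\qquad \gamma=\gamma(t,\ell)=Q_L/Q_\ell .
\]
Note that $\eps(t,L)=0$. We follow the quantities
\begin{equation}\label{eq:run}
\begin{gathered}
\tau=\log\chi,\qquad \beta=\frac{\chi'}{\chi^2},\qquad V=\frac{\chi_2}{\chi^3},\qquad M=V\chi^2,\\
\xi^2=\frac{m_2/\chi+\varsigma^2}{12},\qquad Z=\frac{12\xi^2}{\varsigma^2\chi},\qquad u=\frac{V^2\chi^3}{(4\pi\xi^2)^3}=\frac{u_0V^2}{Z^3},
\end{gathered}
\end{equation}
where $u_0=(3/\pi\varsigma^2)^3\asymp L^{-6}$. At time $0$ we have $\beta=V=Z=1$. Set
\[
N=u_0^{-1}+\tfrac74\tau,\qquad \zeta=u_0N,\qquad \Lambda=e^{(\log N)^2},\qquad \Gamma(k)=\frac{\chi}{1+\xi^2|k|^2}.
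\]

A range $\ell$ is \emph{admissible} at time $s$ if $\ell\ge\max(L,\xi_s\Lambda^{-1/4})$ and either $\ell=L$ or $\ell\le\xi_s/N$. A \emph{window of precision $\pp$} is an interval $[s,t]$ with $\chi_t\le\Lambda\chi_s$, together with an admissible $\ell$ such that $\eps(s,\ell)\le N^{-\pp}$. In a window we write $j=j_\ell$ and $\gamma=\gamma(s,\ell)$.

Until Section \ref{sec:close} we assume the following at all times up to the current one. The absolute constant $\pp_0$ is fixed in Section \ref{sec:lln}.
\begin{itemize}
\item[(H1)] $\beta\zeta^{2/7}$, $V\zeta^{4/7}$ and $Z\zeta^{1/21}$ lie in $[\frac12,2]$. In particular $u\asymp1/N$.
\item[(H2)] $Q_\rho\ge(1-N^{-1/2})\chi^2$ for all $\rho\ge\max(L,\xi/\Lambda)$.
\item[(H3)] Some admissible $\ell$ has $\eps(t,\ell)\le N^{-\pp_0}$.
\end{itemize}

{\bf Conventions.} We write $f\approx g$ for $f=(1+O(N^{-c}))g$, where $c>0$ may decrease from line to line. Powers of $\log N$ are absorbed into such errors. The letter $K$ denotes a bound $CN^C$ whose exponent depends only on the number of points or the order of the moments involved. It does not depend on $\pp_0$.

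Statements hold once $N$ is large in terms of the exponents chosen. In Sections \ref{sec:mom}--\ref{sec:second} this is a condition on $L$, and afterwards it is a condition on $t$. While $\chi$ changes by a bounded power of $\Lambda$, the value of $N$ changes by a factor $1+o(1)$, and (H1) gives $\delta\chi_s\ls N^{2/7}$.

\subsection{Crude bounds}
\begin{lemma}\label{lem:exp}
We have $\sum_xG(x)e^{|x|/N^2\xi}\le2\chi$.
\end{lemma}
\begin{proof}
Put $r=N^2\xi$, and choose $s$ with $\chi_s=\max(1,\chi/N^2)$. By induction the bound holds at time $s$, so $\sum_{|y|>r/20}G_s(y)e^{|y|/r}\le2\chi_se^{-cN}$.

Let $|x|>r/5$, and take a self-avoiding path of blobs from $0$ to $x$. Consider the first blob whose exit point $a$ has $|a|>r/10$. Either $|a|\le r/5$ and a sprinkled edge leaves $a$, or this blob joins two points more than $r/20$ apart. Apply BK, and note that $\delta m_2/r^2\ls1/N$. For $\Sigma=\sum_xG(x)\min(e^{|x|/r},n)$ we obtain
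\[
\Sigma\le e^{1/5}\chi+C\Sigma/N+C(1+\delta\chi)\chi_se^{-cN}(1+\delta\Sigma).
\]
Since $\delta\chi\le K$, this gives $\Sigma\le2\chi$. Let $n\to\infty$.
\end{proof}

Thus, outside an event of probability $e^{-cN^2}$, the cluster of a given point has diameter at most $N^4\xi$, volume at most $N^2\chi^2$ and chemical diameter at most $N^2\chi$. All our weights are polynomial in $L$ and $\chi\le e^N$, so we ignore the exceptional event from now on.

\begin{lemma}\label{lem:prop}
Let $\cD=e-\gamma(s,\ell)e_\ell$, and let $\Delta(C,C')$ be the sum of $|\cD(B,B')|$ over blobs $B\subset C$, $B'\subset C'$. Then
\[
\la|\cD|m\ra_t\le\la\Delta m\ra_t\le\eps(s,\ell)\chi_s^2(1+\delta\chi_t)^2 .
\]
\end{lemma}
\begin{proof}
The function $\cD$ is additive in each argument, which gives the first inequality. For the second, condition on $B,B'$. A point of $C\setminus B$ is reached through a sprinkled edge leaving $B$, and likewise for $C'$. The two connections are disjoint, so BK applies.
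\end{proof}

Consequently, in a window of precision $\pp$, we may replace $e$ by $\gamma e_\ell$ in $\la eF\ra$ whenever $|F|\le K|C|^p|C'|^q$ with $p,q\ge1$. The cost is at most $KN^{-\pp}\chi^{2p+2q-2}$. We call this a \emph{replacement error}.

\section{Moment estimates}\label{sec:mom}
\subsection{First-order asymptotics}
Given a kernel $j$, define the following sums over all displayed points:
\[
h_0=\sum j(b)H(0x;by),\quad h_1=\sum j(b)H(0xx';by),\quad h_2=\sum j(b)H(0x;by)|x-y|^2 .
\]
Put $\varsigma_\ell^2=\sum|x|^2j_\ell(x)$. Up to replacement errors, Russo's formula in a window reads
\begin{equation}\label{eq:flow}
\begin{gathered}
\chi'=\gamma(\chi^2-h_0),\qquad \chi_2'=3\gamma(\chi\chi_2-h_1),\\
12(\chi\xi^2)'=\gamma\big(24\chi^2\xi^2-h_2-\varsigma^2h_0+(\varsigma_\ell^2-\varsigma^2)\chi^2\big).
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:first}
(a) Throughout a window, $\beta=\gamma(1+O(N^{-1/2}))$. In particular $\delta\gamma\chi_s\le1+O(N^{-1/2})$.

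(b) We have $\chi_n\ls\chi M^{n-1}$ and $m_q\ls\chi\xi^q$ for $n,q\le5$. The same holds for larger $n,q$ if windows of high enough precision are available.

(c) For $\rho$ as in (H2) and $1\le|X|,|Y|\le3$,
\[
\sum_{b,X,Y}j_\rho(b)H(0X;bY)\ls N^{-1/4}\chi^2M^{|X|+|Y|-2}.
\]

(d) The $\tau$-derivatives of $\log V$ and $\log Z$ are $O(N^{-1/4})$. If $\chi\ge N$, then $\chi_3\approx3V^2\chi^5$.
\end{lemma}
\begin{proof}
Part (a) follows from \eqref{eq:flow} and (H2).

For (b), Russo's formula gives $\chi_n'=\frac12\sum_{i=1}^n\binom{n+1}i\la e|C|^i|C'|^{n+1-i}\ra$. Replace $e$ by $\gamma e_\ell$ and use BK. By induction on $n\ge3$,
\[
d\chi_n/d\tau\le(n+1+O(N^{-1/2}))\chi_n+C\chi M^{n-1}.
\]
The last term grows like $\chi^{2n-1}$, and $2n-1>n+1$. Integrate either from time $0$ or over a window with $\chi_t/\chi_s$ a large power of $N$, starting from the tree-graph bound. Similarly $dm_q/d\tau\le(2+O(N^{-1/2}))m_q+C\chi\xi^q$ for $q\ge3$. Here we start from Lemma \ref{lem:exp} and use $1+q/2>2$.

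For (c), let $A=C(0)$. Let $C_1$ be the cluster of $b$ in an independent copy, and let $C_2\subset C_1$ be its cluster off $A$. With $p=|X|$ and $q=|Y|$, the sum equals $\sum_bj_\rho(b)\E[|A|^p(|C_1|^q-|C_2|^q)]$. For $p=q=1$ it is at most $N^{-1/2}\chi^2$ by (H2). In general Cauchy--Schwarz bounds it by $q(N^{-1/2}\chi^2)^{1/2}(\chi_{2p-1}\chi_{2q-1})^{1/2}$.

In the same way $h_2\ls N^{-1/4}\chi^2\xi^2$. The term $\varsigma_\ell^2-\varsigma^2$ in \eqref{eq:flow} vanishes if $\ell=L$ and is $O(\xi^2/N^2)$ otherwise. This gives the first part of (d). The second part follows by integrating $\chi_3'\approx\beta(4\chi\chi_3+3\chi_2^2)$.
\end{proof}

\begin{lemma}\label{lem:four}
Uniformly in $k$, we have $|\hat G(k)-\Gamma(k)|\ls(N^{-c}+\chi^{-c})\chi$.
\end{lemma}
\begin{proof}
In a window, $y=\hat G(k)/\chi\in[0,1]$ satisfies $dy/d\tau=\hat\jmath y^2-y+O(N^{-1/2})$. With $\lambda=\chi_t/\chi_s$, Gronwall's inequality gives
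\begin{equation}\label{eq:ric}
y_t=\big(\lambda/y_s-(\lambda-1)\hat\jmath\big)^{-1}+O(\lambda N^{-1/2}).
\end{equation}
Fix a small $c_1>0$. If $\chi_t\le N^{3c_1}$, take $s=0$ and $\ell=L$. The claim then follows from $Z\approx1$, the Taylor expansion of $\hat J$, and $1-\hat J\gtrsim\min(1,L^2|k|^2)$.

Otherwise take $\lambda=N^{c_1}$, so that $\ell\ls\xi_s/\lambda$. The fourth moment bound gives
\[
1-y_s=\xi_s^2|k|^2\big(1+O(\xi_s^2|k|^2+\lambda^{-1})\big).
\]
With \eqref{eq:ric}, this proves the claim for $\xi_s|k|\le\lambda^{-1/4}$. For larger $k$ we have $1-y_s\gtrsim\lambda^{-1/2}$. This follows from the same expansion while $\xi_s|k|$ is small, and otherwise from the claim at time $s$, by induction. Then $y_t$ and $\Gamma/\chi$ are both $O(\lambda^{-1/2})$.
\end{proof}

\subsection{Tree majorants}
Let $|X|,|Y|\ge2$. For a split $\{X_1,X_2\}$ of $X$, put $W_1=X_1a$ and $W_2=bX_2$. Russo's formula gives
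\begin{equation}\label{eq:Hflow}
\partial_tH(X;Y)=\sum_{a,b}J(a-b)\Big\{\Pp(Xa|bY)+\sum_{\text{splits of }X}\big[\Pp(W_1|W_2)T(Y)-\Pp(W_1|W_2|Y)\big]+\cdots\Big\},
\end{equation}
where the dots stand for the same sum with $X$ and $Y$ exchanged.

\begin{lemma}\label{lem:brack}
The square bracket in \eqref{eq:Hflow} lies between $\mathcal M-\mathcal E$ and $\mathcal M$, where
\begin{align*}
\mathcal M&=H(W_1;Y)T(W_2)+H(W_2;Y)T(W_1),\\
\mathcal E&=\sum_z\Big\{T(W_1z)T(zW_2)T(Yz)+\sum_{i=1,2}\big[H(W_iz;Y)+H(W_i;Yz)\big]T^z(W_{3-i})\Big\}.
\end{align*}
\end{lemma}
\begin{proof}
Condition on the cluster $A$ of $Y$ and work in an independent copy. The bracket is the difference of the probabilities of two events:
\begin{itemize}
\item[(i)] $W_1$ and $W_2$ are connected in different clusters, and at least one is cut by $A$;
\item[(ii)] $W_1$ and $W_2$ are connected in different clusters off $A$, but these clusters are joined through $A$.
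\end{itemize}
In (ii), a shortest path between the two clusters passes through some $z\in A$. Then $W_1z\circ zW_2$ occurs, which gives the first term of $\mathcal E$.

In (i), suppose $W_i$ is cut, and condition on its cluster $A'$ in the copy. The probability that $W_{3-i}$ is connected off $A'$ lies between $T(W_{3-i})-\sum_{z\in A'}T^z(W_{3-i})$ and $T(W_{3-i})$. If $z\in A'$ then $W_iz$ is cut. This gives $\mathcal M$ and the terms $H(W_iz;Y)$.

It remains to subtract the event that both tuples are cut. Given $A$ and $A'$, its probability is at most $\sum_{z\in A}T^z(W_{3-i})$. This gives the terms $H(W_i;Yz)$.
\end{proof}

Fix a window. Let $U$ be the convolution exponential of $\gamma\int_s^tj*G_v\,dv$. For a binary tree $\ft$ with $n$ labelled leaves, define $\bar T^\ft$ as follows.
\begin{itemize}
\item For $n=2$ it is $\bar G=U*G_s$.
\item For $n=3$ it is $T_s$ convolved with $U$ in each variable.
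\item For $n\ge4$ it vanishes at time $s$, and its derivative is a sum over the edges of $\ft$. An edge that divides $\ft$ into $\ft_1,\ft_2$ contributes $\gamma\sum_{a,b}\bar T^{\ft_1}(X_1a)j(a-b)\bar T^{\ft_2}(bX_2)$. For a leaf edge, the two-point factor here is $G$ itself.
\end{itemize}
Let $\bar T(X)$ be the sum over all trees. Let $\bar H(X;Y)$ be the sum over \emph{separating} trees, meaning those with an edge that separates $X$ from $Y$.

\begin{proposition}\label{prop:maj}
In a window of precision $\pp$, for tuples with $n$ points in total:

(a) The norms $\|(T-\bar T)^+\|$ and $\|(H-\bar H)^+\|$ are at most $K(N^{-\pp}+\mathbf 1_{n\ge4}\chi_s/\chi)\chi^{2n-3}$.

(b) We have $0<\hat U\ls1+\Gamma/\chi_s$.

(c) Suppose $\chi_s\ge N$, and also $\chi\ge N\chi_s$ if $n\ge4$. If all momenta are $O(k_0)$, where $k_0=1/(N^5\xi_s)$, then the Fourier transform of $\bar T^\ft$ is $\approx V^{n-2}\prod_f\Gamma(k_f)$. The product is over the edges of $\ft$, and $k_f$ is the momentum through $f$.
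\end{proposition}
\begin{proof}
(a) Replace $J$ by $\gamma j$ in Russo's formula for $T$ and in \eqref{eq:Hflow}. In \eqref{eq:Hflow} it suffices to consider tuples of diameter at most $N^5\xi$. We treat the two terms of each bracket separately, conditioning on the two clusters that merge. The replacement error has norm at most $KN^{-\pp}\chi^{2n-2}$.

By BK and Lemma \ref{lem:brack}, $T$ and $H$ are then subsolutions of the systems solved by $\bar T$ and $\bar H$. For $H$, the term $\Pp(Xa|bY)$ corresponds to the separating edge, and the terms of $\mathcal M$ correspond to the other edges. The initial error is zero for $n\le3$, and is $O(\chi_s^{2n-3})$ otherwise, by \eqref{eq:Hbasic}.

By Lemma \ref{lem:first}(a), an error made at time $v$ grows by a factor $O((\chi/\chi_v)^n)$, or $O(\chi/\chi_v)$ when $n=2$. Induction on $n$ gives (a).

(b) Lemmas \ref{lem:first} and \ref{lem:four} give, for every $k$,
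\begin{equation}\label{eq:U}
\log\hat U=\int_s^t\gamma\hat\jmath\,\hat G_v\,dv=\log(\Gamma_t/\Gamma_s)+O\big(N^{-c}+\chi_s^{-c}+\ell^2/\xi_s^2\big).
\end{equation}
Also $\Gamma_t/\Gamma_s\ls1+\Gamma_t/\chi_s$.

(c) At these momenta $\chi_s\hat U\approx\Gamma$, and $\hat T_s\approx\|T_s\|$ for $n\le3$. This settles $n\le3$. For $n\ge4$, divide the transform by $\prod\chi_s\hat U(k_f)$, the product over leaf edges. The derivative of the quotient involves only internal edges. By induction on $n$, the quotient is $\approx V^{n-2}\prod(\Gamma_t-\Gamma_s)(k_f)$, the product over internal edges. Finally $\Gamma_t-\Gamma_s\approx\Gamma_t$.
\end{proof}

\subsection{Three consequences}
Let $\nabla=\int\hat G^3=\sup G*G*G$. The Hausdorff--Young inequality gives $\|G*G\|_3\le\nabla^{2/3}$.

\begin{lemma}\label{lem:three}
(a) We have $\nabla\ls N^2$.

(b) If $\chi\ge N^C$ for a suitable absolute $C$, then $\|\Theta\|_2^2\approx V^2\chi^2\int\Gamma^4\approx u\chi^3/6$. Moreover $\la e_\rho^2m\ra\le\|\Theta\|_2^2$ for all $\rho$, and $\la e_\rho^2m\ra\approx\|\Theta\|_2^2$ if $\max(L,\xi/\Lambda)\le\rho\le\xi/N$.

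(c) If $1\le\mu\le\min(\chi,\Lambda)$, then $\E[|C(0)|\wedge(M/\mu)]\ls\chi\mu^{-1/2}$.
\end{lemma}
\begin{proof}
(a) Take $\chi_s=\max(1,\chi/N^3)$. Proposition \ref{prop:maj} bounds the transform of $\bar G$ by $C(\Gamma+\chi_s)$, and it bounds $\|(G-\bar G)^+\|$ by $\chi/N^3$. Hence
\[
\int\hat G^4\ls\int\Gamma\hat G^3+(1+\chi/N^3)\nabla .
\]
By Young's inequality we may replace $\int\Gamma\hat G^3$ by $\int\Gamma^4\ls\chi^4/\xi^6$. Now $\nabla'\le3\int\hat G^4$, and (H1) gives $\int(1+\chi/N^3)\,dt\ls1$ and $\int\chi^4\xi^{-6}dt\ls N^2$. Apply Gronwall's inequality.

(b) Take $\chi/\chi_s$ to be a large absolute power of $N$, and put $\bar\Theta=\hat U(0)\,U*U*\Theta_s$. Momenta below $k_0$ contribute $\approx V^2\chi^2\int\Gamma^4$ to $\|\bar\Theta\|_2^2$. The other momenta contribute at most $K(\chi/\chi_s)^2\|\Theta_s\|_2^2\le K\chi_s\chi^2$.

The excess $(\Theta-\bar\Theta)^+$ has $\ell^1$ norm at most $KN^{-\pp_0}\chi^3$ and $\ell^3$ norm at most $\chi\nabla^{2/3}$. So it is negligible in $\ell^2$, and the upper bound on $\|\Theta\|_2$ follows.

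Since $\|\bar\Theta\|_1\approx\|\Theta\|_1$, we also have $\hat\Theta=V\chi\Gamma^2+O(N^{-c}\chi_2)$ below $k_0$. Let $\mu$ be a small power of $N$. Then the momenta $|k|\le\mu/\xi$ already contribute $\approx V^2\chi^2\int\Gamma^4$ to $\|\Theta\|_2^2$. Direct integration gives the value $u\chi^3/6$.

The bound on $\la e_\rho^2m\ra$ is the BK inequality. With $\rho'=\xi/\mu^2$, Lemma \ref{lem:first}(c) gives
\[
\la e_\rho e_{\rho'}m\ra\ge\int\hat\Theta^2\hat\jmath_\rho\hat\jmath_{\rho'}-C\rho'^{-6}N^{-1/4}\chi_2^2\approx\|\Theta\|_2^2 .
\]
Conclude by Cauchy--Schwarz.

(c) We may assume that $\mu$ is large. Put $n=M/\mu$ and $y=n\E[1-e^{-|C(0)|/n}]$, and choose $s$ with $M_s=4n$. Apply the Paley--Zygmund inequality to the size-biased volume. It gives $y_s\le(1-c)\chi_s$.

Color vertices green independently, each with probability $1-e^{-1/n}$. Suppose $0$ reaches a green vertex at time $t$ but not at time $s$. Then its blob $B$ has no green vertex, and a sprinkled edge joins $B$ to a blob that reaches one off $B$. Use (H3) to write $e\le\gamma e_\ell+|e-\gamma e_\ell|$, and note that $|B|e^{-|B|/n}\le n(1-e^{-|B|/n})$. We get
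\[
y_t\le y_s+\delta\gamma y_sy_t+\delta N^{-\pp_0}\chi_s^2(1+\delta y_t).
\]
By Lemma \ref{lem:first}(a), $y_t\ls\chi_s\ls\chi\mu^{-1/2}$.
\end{proof}

\section{A law of large numbers for contacts}\label{sec:lln}
\begin{proposition}\label{prop:lln}
For each $\pp$ there is $\rr=\rr(\pp)\ge2$ such that $\eps(t,\ell)\le N^{-\pp}$ whenever $\max(L,\xi\Lambda^{-1/4})\le\ell\le\xi N^{-\rr}$.
\end{proposition}

Let $\cD=e-\gamma e_\ell$, where $|\gamma|\le2$. At each time define
\[
\na=\chi^{-2}\la|\cD|m\ra,\qquad \nb^2=\xi^6\chi_2^{-2}\la\cD^2m\ra .
\]
Both are $O(1)$, by Lemma \ref{lem:three}(b). Call a pair of clusters \emph{$\mu$-typical} if both volumes are at least $M/\mu$ and the mean square distance between their points is at most $\mu^2\xi^2$. Let $\na^\mu$ be the contribution of the other pairs to $\na$.

Let $\nu_\mu$ be the measure on pairs given by $F\mapsto\chi^{-2}\la e_\rho mF\ra$, where $\rho=4\mu\xi$. Its mass is at most one. A typical pair has $e_\rho\gtrsim\mu^{-8}M^2\xi^{-6}$, so Cauchy--Schwarz gives
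\begin{equation}\label{eq:CS}
\chi^{-2}\la|\cD mF|\ra\ls\|F\|_\infty\na^\mu+\mu^4\nb\,\|F\|_{L^2(\nu_\mu)} .
\end{equation}
For a function $F$ of two pairs, the corresponding double sum is $O(\|F\|_\infty\na\,\na^\mu+\mu^8\nb^2\|F\|_{L^2(\nu_\mu\otimes\nu_\mu)})$.

We compare times $s<t$ with $\ell\le\xi_s$ and $\chi_t/\chi_s=\lambda$. Below, $\mu$ is at most an absolute power of $N$, and $\lambda$ is a much larger power of $N$. The letter $\nu$ denotes any of the measures $\nu_{\mu'}$ at time $s$, with $\mu'$ in the same range as $\mu$.

Let $\cD'=e-\gamma'e_{\ell'}$ be given by (H3) at time $s$. The expected number of sprinkled edges between blobs $B$ and $B''$ is at most $\delta e(B,B'')$. For products of such factors we use
\begin{equation}\label{eq:tel}
\prod_ie^{(i)}\le\prod_i\gamma'e^{(i)}_{\ell'}+\sum_i|\cD'^{(i)}|\prod_{i'\ne i}e^{(i')} .
\end{equation}

\subsection{Atypical pairs}
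\begin{lemma}\label{lem:one}
We have $\na^\mu_t\le\chi_s^{-2}\la|\cD|mw\ra_s+K/\lambda$ for a function $w\ge0$ such that
\[
w\le K(\mu^{-1/2}+\lambda^{-1})\qquad\text{and}\qquad w\le C\mu^{-1/2}+K/\lambda+w'.
\]
Here $0\le w'\le K$ and $\int w'\,d\nu\le KN^{-\pp_0}$.
\end{lemma}
\begin{proof}
Let $(B,B')$ be a pair of blobs of total diameter at most $\xi_t$; other pairs may be ignored. Let $C,C'$ be their clusters at time $t$. Define $\lambda^2m(B,B')w$ as the conditional expectation of $|C||C'|$ on the event that $C,C'$ are distinct and atypical.

Write $|C||C'|$ as a sum over $x\in C$ and $y\in C'$. Bound the indicator of being atypical by
\[
\mathbf 1_{|C|<M_t/\mu}+\mathbf 1_{|C'|<M_t/\mu}+|x-y|^2/(\mu\xi_t)^2 .
\]
Terms with $x\in B$ or $y\in B'$ contribute at most $K/\lambda$ to $w$.

In the other terms, $x$ and $y$ lie in disjoint branches attached by sprinkled edges. By BK and Lemma \ref{lem:three}(c), they contribute $O((\delta\chi_s)^2\mu^{-1/2})$. This is the first bound.

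Alternatively, apply \eqref{eq:tel} to the two sprinkled edges. The main term contributes $O((\delta\gamma'\chi_s)^2\mu^{-1/2})=O(\mu^{-1/2})$. Let $w'$ be the remainder, truncated at $K$. To integrate it against $\nu$, condition on the two blobs in the factor $|\cD'|$ and apply BK to all other connections. The result is at most $K\chi_s^{-2}\la|\cD'|m\ra_s$.
\end{proof}

\subsection{The second moment}
\begin{lemma}\label{lem:two}
There are functions $r_1,r_2$ of two pairs $\Pi_1,\Pi_2$ such that
\[
\la\cD^2m\ra_t=\|\Theta_t\|_2^2\,\chi_s^{-4}\big\la\big\la(\cD m)(\Pi_1)(\cD m)(\Pi_2)(1+r_1+r_2)\big\ra\big\ra_s+O(K\chi_t^3/\lambda).
\]
They satisfy
\[
|r_1|\le1,\quad \|r_1\|_{L^2(\nu\otimes\nu)}\ls N^{-c},\quad 0\le r_2\le K,\quad \|r_2\|_{L^1(\nu\otimes\nu)}\le KN^{-\pp_0}.
\]
\end{lemma}
\begin{proof}
Expand $\la\cD^2m\ra_t$ as a sum over points $x\in C$, $y\in C'$ and pairs of blobs $\Pi_i=(B_i,B_i')$ with $B_i\subset C$, $B_i'\subset C'$. Call a term \emph{good} if both of the following hold.
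\begin{itemize}
\item[(1)] $\Pi_1$ and $\Pi_2$ are at $\ell^\infty$ distance more than $L$.
\item[(2)] The point $x$ lies in a connected set of blobs, not containing $B_1$ or $B_2$, that is joined to each of them by a sprinkled edge. The same holds for $y,B_1',B_2'$.
\end{itemize}

{\bf Bad terms.} Use $|\cD|\le e+2e_\ell$. If (1) fails, the two contacts are within distance $r=CN^4\xi_s$. By BK and H\"older's inequality, these terms contribute $O(\chi_t^2r^2\|G*G\|_3^2)$.

If (1) holds and (2) fails, then in one cluster the tree joining the two contact points to the free point branches inside a contact blob. One line of that tree is then $G_s$, and the contribution is $O(\chi_t^2\chi_s\nabla)$. Both bounds are $O(K\chi_t^3/\lambda)$.

{\bf Good terms: upper bound.} Under (1), the events that $\Pi_1$ and $\Pi_2$ consist of blobs are independent. Let $\mathcal W(\Pi_1,\Pi_2)$ be the conditional expected number of good $(x,y)$, summed over translates of $\Pi_2$. Put
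\[
r_0=\frac{\chi_s^4\,\mathcal W}{m(\Pi_1)m(\Pi_2)\|\Theta_t\|_2^2}.
\]
Sum over the four sprinkled edges in (2), and apply BK. Then apply Cauchy--Schwarz to the sum over translates. This gives $r_0\le(\delta\chi_s)^4\le K$.

With \eqref{eq:tel}, the same argument gives $r_0\le(\delta\gamma'\chi_s)^4+r'\le1+CN^{-1/2}+r'$, where $r'$ collects the terms containing $|\cD'|$. We claim that $\int r'\,d\nu^{\otimes2}\le KN^{-\pp_0}$.

Consider the term with $|\cD'(B_1,B'')|$, and condition on $B_1,B''$. The three other marked blobs each give a factor $G_s$. The four sprinkled edges give $\delta^4$, and $C'$ gives $\chi_tG*G$. Summed over $x$, the probability that $B''$ is joined both to $x$ and to a given point $y'$ is at most
\[
\sum_{b\in B''}\big[\delta\chi_t\,J*G*G+|B''|(1+\delta\chi_t)(\mathbf 1_{\{0\}}+\delta J*G)\big](y'-b).
\]
These kernels form one cycle. Bound the convolution of three of its two-point functions by $\nabla$, choosing factors $G_t$ when possible, and bound the others by their $\ell^1$ norms. The result is at most $KN^{-\pp_0}\chi_t^3$. Since $\|\Theta_t\|_2^2\asymp\chi_t^3/N$, the claim follows.

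{\bf Good terms: total mass.} Apply the same expansion with $\cD$ replaced by $e_\rho$, where $\rho=4\mu'\xi_s$. It shows that $\int r_0\,d\nu^{\otimes2}=\la e_\rho^2m\ra_t/\|\Theta_t\|_2^2+O(K\mu'^2/\lambda)$. By Lemma \ref{lem:three}(b), this is at least $1-CN^{-c}$.

Together with the upper bound, we get $\|r_0-1\|_{L^1(\nu\otimes\nu)}\ls N^{-c}$. Take $r_1=\min(r_0,2)-1$ and $r_2=(r_0-2)^+$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:lln}}
Take times $s_0<s_1<\cdots$ at which $\chi$ is successively multiplied by $\lambda$, with $\xi_{s_0}\ge\lambda\ell$. Let $\cD_i=e-\gamma(s_i,\ell)e_\ell$, so that $\la\cD_im\ra_{s_i}=0$. Fix $i\ge2$. Let $\mathcal N$ be the largest value of $\na+\nb$ for $\cD_i$ at the times $s_{i-2},s_{i-1},s_i$.

The first bound of Lemma \ref{lem:one} gives $\na^{\mu'}\le K\mu'^{-1/2}\mathcal N+K/\lambda$ at $s_{i-1}$ and $s_i$. Choose $\mu'$ to be a large absolute power of $N$, and then choose $\pp_0$ large. By \eqref{eq:CS} with this $\mu'$, the terms $w'$ contribute at most $\mathcal N/N+K/\lambda$. The term $r_2$ contributes at most $\mathcal N^2/N+K/\lambda$ to $\nb^2$.

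The second bound of Lemma \ref{lem:one} now gives $\na^\mu\ls\mu^{-1/2}\mathcal N+K/\lambda$ at $s_i$ and $s_{i+1}$, for $\mu\le N$. In Lemma \ref{lem:two}, the term $1$ contributes zero. So at time $s_{i+1}$, for all $\mu_1,\mu_2\le N$,
\[
\nb^2\ls(\mu_2^{-1/2}+\mu_2^8N^{-c})\mathcal N^2+K/\lambda,\qquad \na\ls\mu_1^{-1/2}\mathcal N+\mu_1^4\nb+K/\lambda .
\]
Let $\mu_2$ be a small power of $N$ and $\mu_1$ a much smaller one. Write $y_i$ for the value of $\na+\nb$ for $\cD_i$ at time $s_{i+1}$. Then $y_i\ls N^{-c}\mathcal N+K\lambda^{-1/2}$.

By (H2), $|\gamma(s_{i+1},\ell)-\gamma(s_i,\ell)|\ls y_i$. The norms $\na,\nb$ of $e_\ell$ are bounded, so $\mathcal N\ls\max(y_{i-1},y_{i-2},y_{i-3})$ for $i\ge3$. Hence
\[
y_i\ls N^{-c}\max(y_{i-1},y_{i-2},y_{i-3})+K\lambda^{-1/2}.
\]
Choose $\lambda$ so that the last term is at most $N^{-\pp-1}$. After a number of steps depending only on $\pp$, we have $\eps(s_{i+1},\ell)\ls y_i\ls N^{-\pp-1}$. If $\rr$ is large, the steps can be placed so as to end at $t$. \qed

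Taking $\ell=\max(L,\xi_sN^{-\rr(\pp)})$, we now have windows of every precision.

\section{Second-order estimates}\label{sec:second}
In Sections \ref{sec:diag} and \ref{sec:loop} we assume $\chi\ge\Lambda$.

\subsection{Diagrams}\label{sec:diag}
A \emph{diagram} is a product of factors $T$ and $H$ in which some leaves are identified, and some pairs of leaves are joined by kernels $j_\rho$. We call these kernels \emph{contacts}. Deleting the contacts must leave a tree. All points are summed modulo translations, and a leaf joined to nothing is called \emph{free}. The ranges $\rho$ will always exceed $\xi N^{-C}$ for some fixed $C$.

Call an error \emph{tiny} if it is at most $N^{-\pp}$ times the power of $\chi$ carried by the main term, for an exponent $\pp$ that we may take as large as we like.

Given a diagram, choose a \emph{deep} window: one whose ratio $\chi/\chi_s$ and whose precision are very large compared with the ratios $\xi/\rho$. The errors in Proposition \ref{prop:maj}(a) are then tiny, even after each contact is bounded by its supremum. Momenta above $k_0$ also make a tiny contribution, because $|\hat\jmath_\rho(k)|\ls(\rho|k|)^{-8}$.

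So a diagram is bounded, up to a tiny error, by a sum of momentum integrals. These have a factor $\Gamma$ for each edge, or \emph{line}, of the trees $\ft$, and a factor $V$ for each of their internal vertices. Put $\mathcal I=\int_{|k|\ls k_0}\Gamma^3\ls\chi^3\xi^{-6}\log N$. By (H1),
\begin{equation}\label{eq:small}
V^2\mathcal I\ls N^{-1}\log N,\qquad V\mathcal I\ls N^{-3/7}\log N .
\end{equation}

\begin{lemma}\label{lem:diag}
Consider such an integral with $l\le2$ contacts and $n$ lines. Suppose there is a free leaf, all branch points have degree three, and every cycle has at least three lines. Then the integral of the product of the factors $\Gamma$ is $O(\chi^{n-3l}\mathcal I^l)$.
\end{lemma}
\begin{proof}
We use $\Gamma\le\chi$ for surplus lines. The claim is immediate for one cycle or for two cycles with no common line.

Otherwise the cycles form three chains between two branch points, with $n_1,n_2,n_3$ lines. Each contact and each attached branch subdivides a chain, so $n_1+n_2+n_3\ge6$. Any two chains have at least three lines together. We can therefore choose $n_i'\le\min(n_i,3)$ with sum $6$. Young's convolution inequality bounds the integral by $\chi^{n-6}\prod_i\|\Gamma^{n_i'}\|_{3/n_i'}=\chi^{n-6}\mathcal I^2$.
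\end{proof}

The next lemma turns errors that are small in $\ell^1$ into errors that are small in a cycle. A \emph{marginal with $n$ lines} is obtained from some $\bar T^\ft$ by summing over all but two leaves, which are $n$ edges apart in $\ft$, and normalizing to mass one.

\begin{lemma}\label{lem:ui}
Let $\bar f,\bar f'$ be marginals in a deep window, with at least four lines in total. Suppose $|f|\le\bar f$, $|f'|\le\bar f'$ and $\|f\|_1\le N^{-c}$. Then $|(f*f'*j_\rho*j_{\rho'})(0)|\ls N^{-c/9}\xi^{-6}$.
\end{lemma}
\begin{proof}
Smooth each marginal by one of the two contacts. We claim that its $\ell^q$ norm is then $O(\xi^{-6(1-1/q)})$ in the following ranges:
\begin{itemize}
\item $q\le10$, if it has at least three lines;
\item $q\le5/2$, if it has two lines;
\item $q\le5/4$, if it has one line.
\end{itemize}
The first two cases follow from Proposition \ref{prop:maj}(c), the Hausdorff--Young inequality and interpolation.

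For one line, write $\bar G=G_s+\gamma\int j*G_v*\bar G_v\,dv$, and replace $G_v$ by $\bar G_v$ at a tiny cost. After smoothing, $\bar G_v*\bar G_v$ has $\ell^{5/4}$ norm $O(\chi_v^2\xi_v^{-6/5})$. This follows from the two-line case if $\xi_v\ge\rho$, and from the norm of $j_\rho$ otherwise. Integration gives $O(\chi\xi^{-6/5})$, as claimed.

Now use H\"older's inequality for the pair $(f,f')$. Take exponents $(2,2)$ if both have at least two lines, $(5,\frac54)$ if $f'$ has one line, and $(\frac{10}9,10)$ if $f$ has one line. Interpolate the norm of $f$ between $\ell^1$ and the bounds above.
\end{proof}

\subsection{The interaction of two clusters}\label{sec:loop}
\begin{proposition}\label{prop:loop}
Fix $\rr\ge2$ and $\ell_1\asymp\xi N^{-\rr}$. Define $h_0,h_1,h_2$ using $j_{\ell_1}$, and put $I=V^2\int\Gamma^3\hat\jmath_{\ell_1}$. Up to errors $O(N^{-1-c})$,
\[
\frac{h_0}{\chi^2}=I,\qquad \frac{h_1}{\chi\chi_2}=I+\frac u3,\qquad \frac{h_2}{12\chi^2\xi^2}=2I+\frac u{12}.
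\]
\end{proposition}
\begin{proof}
Let $X$ be $ax$ or $axx'$, let $Y=by$, and let $n$ be the number of points. To \emph{close} a function of these tuples means to sum it against $j_{\ell_1}(a-b)$.

Freeze $V$ and $\xi^2/\chi$ at their current values. Let $\mathbf H$ be the sum of $V^{n-2}\prod\Gamma(k_f)$ over separating trees. Its closures are $\chi^2I$ for $n=4$, and $\chi\chi_2(I+2V^2\chi^{-1}\int\Gamma^4\hat\jmath_{\ell_1})$ for $n=5$. The term $2V^2\chi^{-1}\int\Gamma^4\hat\jmath_{\ell_1}$ is $\approx u/3$. So Proposition \ref{prop:maj} gives the upper bounds on $h_0$ and $h_1$.

{\bf Lower bounds.} Take a window that starts when $\xi=\ell_1/N^2$. Choose its precision so that replacement errors remain tiny after closing. Then take a deep window for both $\ell_1$ and the range $\ell$ of this window.

By \eqref{eq:Hflow} and Lemma \ref{lem:brack}, $H$ is a supersolution of the tree system up to the errors $\mathcal E$ and $H(Xa';b'Y)$. These errors are summed against $\gamma j(a'-b')$.

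Each error is a diagram with one contact, or with two after closing. Every cycle has at least three lines. Indeed, a cycle either crosses a separating tree from one side to the other, or it passes between two leaves of a tree with at least three leaves and uses one further line.

Each error has one more cycle than the main terms and at least one more factor $V$. By Lemma \ref{lem:diag} and \eqref{eq:small}, the errors are smaller than the main terms by a factor $N^{-c}$.

Since $\partial_t\Gamma=\beta\Gamma^2$, the function $\mathbf H$ solves the same system exactly, with $\gamma\hat\jmath$ replaced by $\beta$. We compare the two systems in two steps.

First sum over all points. The homogeneous equation grows like $\chi^n$, while $\|\mathbf H\|$ grows like $\chi^{2n-3}$. The norms of the factors $T$ are known from Lemma \ref{lem:first}. So $\|H\|\approx\|\mathbf H\|$ once $\chi$ has grown by a factor $N$. It follows that $H$, and likewise $T$, differs from its deep majorant by a fraction $O(N^{-c})$ of its norm.

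Next close the system, starting when $\xi=\ell_1/N$. At that time the closures of $\mathbf H$ are negligible. The terms with $a,b$ in the same factor give $2\gamma\chi h_0$ for $n=4$, and $3\gamma\chi h_1+\gamma\chi_2h_0$ for $n=5$.

Every other term is a cycle formed by two factors and two contacts. Its marginals have at least $3$ and $1$ lines, or at least $2$ and $2$. By Lemma \ref{lem:ui} we may replace both factors by their majorants. By Proposition \ref{prop:maj}(c), the term then agrees with the corresponding term for $\mathbf H$.

So the deficit $y$ of $h_0/\chi^2$ satisfies $dy/d\tau\ls N^{-1/2}|y|+N^{-1-c}$. The interval has length $O(\log N)$, which proves the lower bound for $h_0$. The bound for $h_1$ follows in the same way.

{\bf The second moment.} Regard the closures of $H$ and $\bar H$, for $n=4$, as measures in $x-y$. We have shown that they are within $O(N^{-1-c}\chi^2)$ in total variation. So the Fourier transform of the first is
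\[
V^2\Gamma(k)^2\int\Gamma(q)^2\Gamma(q+k)\hat\jmath_{\ell_1}(q)+O(N^{-1-c}\chi^2).
\]
H\"older's inequality and a high moment $m_q$ bound its fourth moment by $O(N^{-1+c/4}\chi^2\xi^4)$. Expand both sides to second order at $\xi^2|k|^2=N^{-c/2}$. Integration by parts gives
\[
-V^2\int\Gamma^2\,\Delta_q\Gamma\approx2V^2\int\Gamma|\partial_q\Gamma|^2\approx u\xi^2 .
\]
Comparing the coefficients of $|k|^2$ yields $h_2/12=\chi^2\xi^2(2I+u/12+O(N^{-1-c}))$, with a smaller $c$.
\end{proof}

\subsection{Closing the induction, and proof of Theorem \ref{thm:sub}(a)}\label{sec:close}
We show that each hypothesis holds with room to spare. For (H3), this is Proposition \ref{prop:lln} with $\pp=\pp_0+1$.

Suppose first that $\chi\le\Lambda$, and use the window starting at $0$ with $\ell=L$. There is no replacement error, so $G\le U$. Bound $j_\rho$ by a nonnegative function whose transform is $O(1)$ and is supported in $|k|\le1/\rho$. Then \eqref{eq:AN} and Proposition \ref{prop:maj}(b) give
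\begin{equation}\label{eq:H2}
1-Q_\rho/\chi^2\ls N^{-1}(\log N)^2
\end{equation}
for all $\rho\ge L$. In particular $\beta\approx1$. Also $V,Z,\zeta\approx1$, by Lemma \ref{lem:first}(d).

Now let $\chi\ge\Lambda$. Insert Proposition \ref{prop:loop} in \eqref{eq:flow}. The divergent term $I$ cancels, and we obtain
\[
\frac{d\log V}{d\tau}=-u+O(N^{-1-c}),\qquad \frac{d\log Z}{d\tau}=-\frac u{12}+O(N^{-1-c}).
\]
On an interval of $\tau$ of length at most one, keep $\ell_1$ and $\gamma$ fixed. There $\beta=\gamma(1-I+O(N^{-1-c}))$. With $V$ and $\xi^2/\chi$ frozen, $dI/d\tau=3V^2\chi^{-1}\int\Gamma^4\hat\jmath_{\ell_1}\approx u/2$. So the increment of $\log\beta$ is $-\frac12\int u\,d\tau+O(N^{-1-c})$.

Since $u=u_0V^2/Z^3$, we get $d(1/u)/d\tau=\frac74+O(N^{-c})$. Hence
\begin{equation}\label{eq:u}
u=1/N+O(N^{-1-c}).
\end{equation}
The errors are integrable in $\tau$. So $\beta\zeta^{2/7}$, $V\zeta^{4/7}$ and $Z\zeta^{1/21}$ are all $1+O(u_0^c)$, which improves (H1).

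Let $\rr=\rr(\pp_0)$. For $\rho\ge\frac12\xi N^{-\rr}$, the bound \eqref{eq:H2} follows from Lemma \ref{lem:diag}. For smaller $\rho\ge\max(L,\xi/2\Lambda)$, choose $s$ with $\xi_s=\rho N_s^\rr$. Lemma \ref{lem:prop} and Proposition \ref{prop:lln} give
\[
\frac{Q_\rho(t)}{\chi_t^2}=\frac{\beta(t)}{\beta(s)}\,\frac{Q_\rho(s)}{\chi_s^2}+O(KN^{-\pp_0}).
\]
Since $\beta(t)/\beta(s)=1+O(N^{-1}(\log N)^2)$, we again have \eqref{eq:H2}. This improves (H2).

The hypotheses hold at time $0$. All quantities are continuous in $t<t_c$, and $Q_\rho$ is continuous uniformly in $\rho$. So for $L$ large the hypotheses hold for all $t<t_c$.

By the integrability of the errors, the three products in (H1) converge to positive limits as $t\uparrow t_c$. Integrating $\chi'=\beta\chi^2$ proves Theorem \ref{thm:sub}(a). \qed

\section{Additive quantities}\label{sec:add}
From now on $L\ge L_0$ is fixed and $t\uparrow t_c$, so that $N\asymp\tau$. Constants may depend on $L$, and $\eta>0$ denotes an arbitrarily small exponent.

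Let $\dd$ be one of $P,R,D$. Each decreases when edges are added and is additive across cut vertices. Each depends only on the edges that lie on self-avoiding paths between its arguments. Define $\kappa_\dd$ by
\[
\sum_x\E[\dd(0,x);0\lra x]=\kappa_\dd\chi^2 .
\]
Russo's formula gives $\kappa_P=\varpi\beta$, where $\varpi=\Omega p/(1-p)$ tends to a positive limit. Also $\kappa_P\le\kappa_\dd\le1$. Our goal is the following.

\begin{proposition}\label{prop:kappa}
Put $\theta_R=\frac1{12}$ and $\theta_D=\frac18$. For $\dd=R,D$,
\[
\frac d{d\tau}\log\frac{\kappa_\dd}{\kappa_P}=\theta_\dd u+O(N^{-1-c}).
\]
\end{proposition}

Suppose $x,y,a,b$ lie in one cluster. Let $\mathrm{dec}_\dd$ be the decrease in $\dd(x,y)$ when an edge $\{a,b\}$ is added. Put
\[
\sigma_\dd=\tfrac12|\dd(x,b)+\dd(y,a)-\dd(x,a)-\dd(y,b)|\le\dd(a,b).
\]
Since $P$ is a tree metric, $\sigma_P$ counts the edges that are pivotal both for $x\lra y$ and for $a\lra b$. We have
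\begin{gather*}
\mathrm{dec}_P=\sigma_P,\qquad \mathrm{dec}_R=\frac{\sigma_R^2}{1+R(a,b)},\\
\mathrm{dec}_D=\big(D(x,y)-1-\min\{D(x,a)+D(b,y),\,D(x,b)+D(a,y)\}\big)^+ .
\end{gather*}
The formula for $R$ is the rank-one update of the Laplacian. Each expression is a Lipschitz function of the six distances, and becomes homogeneous when the $1$ is deleted.

For a tree metric, the homogeneous versions equal $\sigma\,g_\dd(\sigma/S)$. Here $S$ is the distance from $a$ to $b$, $\sigma$ is the length shared by the two paths, and
\[
g_P(x)=1,\qquad g_R(x)=x,\qquad g_D(x)=(2-1/x)^+ .
\]
If $\mathrm{dec}_\dd>0$, then $xa\circ by$ or $xb\circ ay$ occurs. By \eqref{eq:Hbasic}, these events are controlled by $H$. Let
\[
\cC_\dd=\tfrac12\sum J(a-b)\,\E[\mathrm{dec}_\dd]
\]
be the total rate of decrease, summed over $x,y,a,b$ modulo translations.

\subsection{Replacing contacts}
\begin{lemma}\label{lem:rep}
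Let $F(a,b)$ depend on the configuration and on a tuple $X$ of $n\ge2$ points. Suppose $|F|\le K\chi$, and $F$ is $K$-Lipschitz in $a$ and $b$ for the metric $D$. Assume one of the following.
\begin{itemize}
\item[(i)] $F$ vanishes unless $a,b$ lie in different clusters, which cover $X$ and each meet $X$.
\item[(ii)] $0\le F\le K(1+D(a,b))$. Also $F$ vanishes unless $Xab$ is connected and $xa\circ bx'$ occurs for some $x,x'\in X$.
\end{itemize}
Then in a window of precision $\pp$,
\[
\Big\|\E\Big|\sum_{a,b}(J-\gamma j)(a-b)F(a,b)\Big|\Big\|\le K\Big(\frac{\chi_s}\chi+\frac{\chi^2}{\chi_s^2}N^{-\pp}\Big)\chi^{2n-1}.
\]
\end{lemma}
\begin{proof}
When $a$ and $b$ move within their blobs, $F$ changes by at most $K\chi_s$. Case (i) therefore follows from Lemma \ref{lem:prop}.

In case (ii), put $F^-(B,B')=(\min_{B\times B'}F-K\chi_s)^+$. We choose $K$ so large that $F^->0$ forces $D(B,B')\ge\chi_s$. Then $0\le F-F^-\le K\chi_s\mathbf 1_{F>0}$. By \eqref{eq:Hbasic}, \eqref{eq:AN} and Lemma \ref{lem:three}(a), this difference contributes at most $K\chi_s\chi^{2n-2}$.

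It remains to sum $|e-\gamma e_\ell|F^-$ over pairs of distinct blobs. Given $B,B'$, the event $F^->0$ requires a path of length at least $\chi_s$ between them, beginning and ending with sprinkled edges. Mark two of its vertices and apply BK. Its probability is then $O(\delta^2|B||B'|\nabla/\chi_s^2)$. Bounding the sum of $F^-$ over $X$ by $K\chi^{2n+1}$ completes the proof.
\end{proof}

The error is tiny if we choose first $\chi/\chi_s$ and then $\pp$. We use the lemma in every application of Russo's formula below, dividing by a power of $\chi$ when needed. It covers mergers through (i), and edges that close a cycle through (ii). Rings on edges that are already open, and the unit length of the new edge, cause errors of the same tiny size.

\subsection{Moments and a law of large numbers}
Let $A=C(0)$. In an independent copy, say that $y$ is \emph{touched} if some self-avoiding path from $b$ to $y$ meets $A$. If $y$ is not touched, deleting $A$ changes neither its connection to $b$ nor its three distances from $b$. By BK,
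\begin{equation}\label{eq:touch}
\sum_{b,y}j(b)\,\Pp(y\text{ is touched}\mid A)\le\chi W,\qquad W:=\sum_{z\in A}(j*G)(z).
\end{equation}

\begin{lemma}\label{lem:W}
For $j=j_\ell$ with $\ell\ge\xi N^{-C}$, the quantity $\E[|A|(1+W);W>N^{-2/5}]$ is tiny.
\end{lemma}
\begin{proof}
The moment $\E[|A|W^q]$ is a diagram. It consists of a tree with leaves $0,x,z_1,\dots,z_q$, together with one more line from each $z_i$ to $0$. Root the tree at $0$, and view each subtree as a function of its total momentum.

A leaf $z_i$ gives $\Gamma^2\in L^{3/2}$. The leaf $x$ gives a point mass of size $\chi$. Each internal vertex convolves the functions of its two children and multiplies by $V\Gamma$, where $\Gamma\in L^3$.

By the inequalities of Young and H\"older, subtrees without $x$ give functions in $L^{3/2}$, and subtrees with $x$ give functions in $L^1$. Hence $\E[|A|W^q]\ls_q\chi(V\mathcal I)^q$. Use \eqref{eq:small}, the inequality $3/7>2/5$, and a large $q$.
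\end{proof}

Put $\mathsf h=\sum_{b,y}j(b)\Pp(by\text{ is cut by }A\mid A)$. Then $\mathsf h\le\chi W$ and $\E[|A|\mathsf h]=h_0\ls\chi^2N^{-1}\log N$. Up to a tiny error,
\begin{equation}\label{eq:Lflow}
(\kappa_\dd\chi^2)'=2\gamma\Big(\kappa_\dd\chi^3-\E\Big[\mathsf h\sum_{x\in A}\dd(0,x)\Big]\Big)-\cC_\dd .
\end{equation}

\begin{lemma}\label{lem:len}
The $\tau$-derivative of $\log\kappa_\dd$ is $O(N^{-1/2})$. For every $q\ge1$,
\[
\mathcal L_q:=\sum_x\E[\dd(0,x)^q;0\lra x]\ls_q\chi(\kappa_\dd\chi)^q .
\]
\end{lemma}
\begin{proof}
By \eqref{eq:Dtail}, all distances may be bounded by $N^\eta\chi$ at a tiny cost. The last two terms of \eqref{eq:Lflow} are then $O(\gamma N^\eta\chi h_0)$. Since $\kappa_\dd\gtrsim N^{-2/7}$, the first claim follows.

For the second, note that closing a cycle only decreases $\mathcal L_q$. A merger produces the terms $\dd(x,a)^i\dd(b,y)^{q-i}$. For $i=0$ and $i=q$, BK bounds each by $\gamma\chi\mathcal L_q$.

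For $0<i<q$, the part where $y$ is not touched is at most $\gamma\mathcal L_i\mathcal L_{q-i}$. By H\"older's inequality, \eqref{eq:touch} and Lemma \ref{lem:W}, the remaining part is at most
\[
\gamma(N^{-2/5}\chi\mathcal L_q)^{i/q}(\chi\mathcal L_q)^{1-i/q},
\]
up to a tiny error. By induction, $d\mathcal L_q/d\tau\le(2+o(1))\mathcal L_q+C\chi(\kappa_\dd\chi)^q$. Since $q+1>2$ for $q\ge2$, we conclude as in Lemma \ref{lem:first}(b).
\end{proof}

From now on we may bound each distance by $N^\eta\kappa_\dd\chi$, at a tiny cost. Fix $t$, and put
\[
\kappa=\kappa_\dd,\qquad \tk=\kappa_\dd(t)/\kappa_P(t),\qquad \psi=\dd-\tk P .
\]

\begin{lemma}\label{lem:psi}
At all times up to $t$ at which $\chi\ge\chi_tN^{-C}$,
\[
\sum_x\E[\psi(0,x)^2;0\lra x]\ls N^{-4/5+\eta}\kappa^2\chi^3 .
\]
Moreover, at time $t$,
\begin{equation}\label{eq:ratio}
\frac d{d\tau}\log\frac{\kappa_\dd}{\kappa_P}=\frac{\tk\cC_P-\cC_\dd}{\beta\kappa\chi^3}+O(N^{-1-c}).
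\end{equation}
\end{lemma}
\begin{proof}
With the sharper bound on distances, the last two terms of \eqref{eq:Lflow} are $O(N^{-1+\eta}\gamma\kappa\chi^3)$. The total $\sum_x\E[\psi(0,x);0\lra x]$ vanishes at time $t$. So it is $O(N^{-1+\eta}\kappa\chi^2)$ throughout the interval.

Write the second moment as $y^2\kappa^2\chi^3$. In its derivative, the squared terms from a merger are at most $2\gamma\chi\cdot y^2\kappa^2\chi^3$, by BK. Cycles contribute $O(N^{-1+\eta}\gamma\kappa^2\chi^4)$.

For the cross term $\psi(x,a)\psi(b,y')$, condition on the cluster of $a$. By \eqref{eq:touch} and Lemma \ref{lem:W}, the conditional mean of $\sum_{b,y'}j(b-a)\psi(b,y')$ is $O(N^{-2/5+\eta}\kappa\chi^2)$, up to a tiny error on average. Cauchy--Schwarz now gives
\[
\frac{d(y^2)}{d\tau}\le-(1-o(1))y^2+CN^{-2/5+\eta}y+CN^{-1+\eta}.
\]
Start when $\chi$ is smaller by a further factor $N$, where $y\ls1$ by Lemma \ref{lem:len}. This proves the first claim.

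For \eqref{eq:ratio}, subtract $\tk$ times \eqref{eq:Lflow} for $P$ from \eqref{eq:Lflow} for $\dd$. The first terms cancel at time $t$. The interaction terms differ by at most $2\gamma$ times
\[
\E\Big[\mathsf h\sum_{x\in A}|\psi(0,x)|\Big]\le h_0^{1/2}\,\E\Big[\mathsf h\sum_{x\in A}\psi(0,x)^2\Big]^{1/2}\ls N^{-1/2-1/5-2/5+\eta}\kappa\chi^3 .
\]
The exponent is $-\frac{11}{10}+\eta$.
\end{proof}

\subsection{The law of the pivotal count}
Put
\[
G_\theta(x)=\E[e^{i\theta P(0,x)};0\lra x],\qquad \Gamma_\theta(k)=\frac\chi{1+\xi^2|k|^2-i\theta\kappa_P\chi}.
\]

\begin{lemma}\label{lem:theta}
There is $c_2>0$ such that $|\hat G_\theta-\Gamma_\theta|\ls N^{-c}\chi$, uniformly in $k$ and in $|\theta|\kappa_P\chi\le N^{c_2}$.
\end{lemma}
\begin{proof}
The phase factorizes at a merger. By \eqref{eq:touch} and Lemma \ref{lem:W}, the two clusters may be treated as independent with an error $O(N^{-2/5}\gamma\chi^2)$ in $\ell^1$. Cycles contribute at most $|\theta|\cC_P$. So $y=\hat G_\theta/\chi$ satisfies \eqref{eq:ric} with error $O(\lambda N^{-2/5})$.

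Take $\lambda=N^{c_1}$ as in Lemma \ref{lem:four}, and put $c_2=c_1/8$. Then $\vartheta=\theta\kappa_P\chi_s$ is $O(\lambda^{-7/8})$. By Lemma \ref{lem:len}, we have
\[
y_s=\hat G_s/\chi_s+i\vartheta+O\big(\vartheta^2+|\vartheta|\xi_s|k|\big),\qquad |y_s|\le\hat G_s/\chi_s+|\vartheta| .
\]
The two ranges of $k$ are now handled exactly as in Lemma \ref{lem:four}.
\end{proof}

Consider two distinct clusters, one containing $x,a,a'$ and the other containing $y,b,b'$. Let $s_1$ be the number of pivotal edges separating $a'$ from both $x$ and $a$, plus the number separating $b'$ from both $y$ and $b$. Define $s_2$ in the same way, with $(a,b)$ and $(a',b')$ exchanged.

For $\rho,\rho'\in[\xi N^{-C},\xi/N]$, sum the probability of this configuration against $j_\rho(a-b)j_{\rho'}(a'-b')$ over all six points modulo translations. Let $\mathfrak m$ be the resulting measure of $(s_1,s_2)/(\kappa_P\chi)$.

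\begin{lemma}\label{lem:beta}
For $g=g_P,g_R,g_D$,
\[
\int g\Big(\frac{s_1}{s_1+s_2}\Big)\,d\mathfrak m=u\chi^3\Big(\int_0^1x(1-x)g(x)\,dx+O(N^{-c})\Big).
\]
\end{lemma}
\begin{proof}
We compute the characteristic function of $\mathfrak m$ at $(\theta_1,\theta_2)\kappa_P\chi$, for $\theta_i$ as in Lemma \ref{lem:theta}. Let $\Theta_\theta$ be $\Theta$ weighted by the phase $e^{i(\theta_1s_1+\theta_2s_2)}$ of a single cluster.

Condition on the first cluster. In an independent copy, the connections and pivotal counts among $y,b,b'$ are unchanged by its removal, unless it meets a self-avoiding path between two of these points. So the characteristic function is $(\Theta_\theta*\Theta_\theta*j_\rho*j_{\rho'})(0)$, up to twice the diagram
\[
\sum_zT(xaa'z)T^z(ybb')
\]
with these two contacts. By Lemma \ref{lem:diag}, this error is $O(V^3\chi^3\mathcal I^2)=O(N^{-c}u\chi^3)$.

Take a deep window. As in Lemma \ref{lem:theta},
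\[
\partial_t\Theta_\theta=\gamma\chi\Theta_\theta+\gamma\,j*(G_{\theta_1}+G_{\theta_2})*\Theta_\theta+O(N^{-c}\gamma\chi\chi_2)\qquad\text{in }\ell^1 .
\]
Define $U_\theta$ like $U$, with $G_\theta$ in place of $G$. Then $\Theta_\theta$ is within $O(N^{-c}\chi_2)$ in $\ell^1$ of $\hat U(0)\,U_{\theta_1}*U_{\theta_2}*\Theta_{\theta}(s)$.

Since $|U_\theta|\le U$, both functions are dominated by the majorant of $\Theta$, up to a tiny error. Lemma \ref{lem:ui} therefore lets us replace one by the other.

By Lemma \ref{lem:theta}, the computation \eqref{eq:U} gives $\chi_s\hat U_\theta\approx\Gamma_\theta$ below $k_0$. So the characteristic function equals $V^2\chi^2\int\Gamma_{\theta_1}^2\Gamma_{\theta_2}^2+O(N^{-c}u\chi^3)$.

Write $\Gamma_\theta^2=\chi^2\int_0^\infty se^{-s\chi/\Gamma_\theta}ds$, and integrate over $k$. We obtain the characteristic function of
\[
u\chi^3\,\frac{s_1s_2\,e^{-(s_1+s_2)}}{(s_1+s_2)^3}\,ds_1ds_2=u\chi^3\,x(1-x)\,dx\ e^{-S}dS,
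\]
where $S=s_1+s_2$ and $x=s_1/S$.

Let $\mu$ be a small power of $N$. By Fourier inversion, the two measures agree within $O(N^{-c}u\chi^3)$ on constants, and on bounded $C\mu$-Lipschitz functions supported in $S\le2\mu$. Multiply $g$ by a Lipschitz cutoff to the region $1/\mu\le S\le\mu$. Applying the same estimate to the cutoff itself bounds the discarded mass.
\end{proof}

\subsection{Closing a cycle: proof of Proposition \ref{prop:kappa}}
Lemma \ref{lem:rep}(ii) replaces $J$ by $\gamma j_\rho$ in $\cC_\dd$, for some $\rho=\xi N^{-C}$. We first show that $\mathrm{dec}_\dd$ may be computed from pivotal edges alone. Put
\[
F=\big|\mathrm{dec}_\dd-\tk\,\sigma_P\,g_\dd\big(\sigma_P/P(a,b)\big)\big|,\qquad \mathcal B=\sum j_\rho(a-b)\,\E F,
\]
where the sum is over $x,y,a,b$ modulo translations.

\begin{lemma}\label{lem:B}
At time $t$, we have $\mathcal B\ls N^{-c}u\kappa\chi^3$.
\end{lemma}
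\begin{proof}
The function $F$ vanishes unless $xa\circ by$ or $xb\circ ay$ occurs. It is at most a constant times $1+\sum|\psi|$, the sum over the six pairs of points. In particular $\mathcal B\ls N^\eta u\kappa\chi^3$ at all the times considered.

We follow $\mathcal B$ from the time when $\chi=\chi_t/N$, keeping $\rho$ and $\tk$ fixed. A new edge $\{a',b'\}$ can act in three ways.

{\bf Case A: it attaches a cluster to the one containing $a$ and $b$.} If $x$ lies in the attached cluster and $y$ does not, then $F$ takes the value it had with $x$ replaced by the point of attachment. If both lie in the attached cluster, then $F=0$. By BK, the contribution is at most $2\gamma\chi\mathcal B$.

{\bf Case B: it joins the cluster of $a$ to that of $b$.} By additivity, $F$ is at most a constant times $K+\sum|\psi|$, the sum now over pairs of marked points in the same old cluster. Condition on the cluster that carries the factor $|\psi|$, and use BK for the other.

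If $x$ and $y$ lie in different old clusters, we get a cycle formed by two three-point functions. If both lie in the cluster of $a$, then $F\ne0$ forces $xa\circ a'y$ or $ya\circ a'x$. We then get a cycle formed by $H$ and $G$. The cluster of $b$ is symmetric.

In each case, the weighted factor is at most $N^\eta\kappa\chi$ times its majorant, up to a tiny error. By Lemma \ref{lem:psi} and H\"older's inequality, its norm is $O(N^{-c}\kappa\chi)$ times that of the majorant. Lemma \ref{lem:ui} bounds the contribution by $O(N^{-c}\gamma u\kappa\chi^4)$.

{\bf Case C: it closes a cycle.} Add the edge $\{a,b\}$ and consider its two-connected block. The value of $F$ depends only on this block and on the vertices at which $x$ and $y$ attach to it. So $F$ changes only if $\{a,b\}$ and $\{a',b'\}$ lie on a common cycle. This forces $aa'\circ bb'$ or $ab'\circ ba'$.

Apply Lemma \ref{lem:rep}(ii) to the absolute change in $F$. In the first alternative, $x$ and $y$ can be attached to the two disjoint connections without destroying disjointness. So \eqref{eq:Hbasic} bounds the event by a sum of terms $H(X;Y)$ with six points, $a,a'\in X$ and $b,b'\in Y$. The second alternative is the same.

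Both contacts cross the separating edge. By Lemma \ref{lem:diag}, the contribution is $O(\gamma N^\eta\kappa\chi\cdot V^4\chi^3\mathcal I^2)=O(N^{-c}\gamma u\kappa\chi^4)$.

Altogether $d\mathcal B/d\tau\le(2+o(1))\mathcal B+CN^{-c}u\kappa\chi^3$. Integration proves the lemma.
\end{proof}

It follows that
\[
\cC_\dd=\tfrac12\gamma\tk\sum j_\rho(a-b)\,\E\big[\sigma_P\,g_\dd(\sigma_P/P(a,b))\big]+O(N^{-c}\gamma u\kappa\chi^3).
\]
Write $\sigma_P$ as a sum over the edges $\{a',b'\}$ that it counts, and close the chosen edge. This costs a factor $p/(1-p)=\varpi J(a'-b')$.

It leaves two distinct clusters, one containing $x$ and one containing $y$. Each contains one of $a,b$, and the two choices cancel the factor $\frac12$. In the notation of Lemma \ref{lem:beta}, $\sigma_P=s_1+1$ and $P(a,b)=s_1+s_2+1$.

Use Lemma \ref{lem:rep}(i) to replace $J$ by a multiple $\approx\beta$ of $j_{\rho'}$. We apply it to the Lipschitz truncations in the proof of Lemma \ref{lem:beta}. Since $\tk\varpi\beta=\kappa$, that lemma gives
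\[
\cC_\dd=\beta\kappa u\chi^3\Big(\int_0^1x(1-x)g_\dd(x)\,dx+O(N^{-c})\Big).
\]
The same formula holds for $\tk\cC_P$, with $g_P=1$. By \eqref{eq:ratio}, the derivative in Proposition \ref{prop:kappa} is $u\int_0^1x(1-x)(1-g_\dd(x))\,dx+O(N^{-1-c})$. The two integrals are
\[
\int_0^1x(1-x)^2dx=\frac1{12},\qquad \int_0^1(1-x)\min(x,1-x)\,dx=\frac18 .
\]
This proves the proposition. \qed

\section{Limit Statements}\label{sec:lim}
\subsection{Proof of Theorem \ref{thm:sub}(b) and Corollary \ref{cor:walk}}
By \eqref{eq:u}, $u=\frac4{7\tau}+O(\tau^{-1-c})$. Proposition \ref{prop:kappa} shows that $\kappa_R/\kappa_P$ and $\kappa_D/\kappa_P$ are asymptotic to positive multiples of $\tau^{1/21}$ and $\tau^{1/14}$.

By Section \ref{sec:close}, $\kappa_P\chi$ is asymptotic to a positive multiple of $\xi^2\tau^{1/21-2/7}=\xi^2\tau^{-5/21}$. The exponents for $R$ and $D$ are therefore $-\frac4{21}$ and $-\frac16$. Choose $a_\dd$ so that the denominators in $\mathbf d_\xi$ are asymptotic to $\kappa_\dd\chi/2$.

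By Lemma \ref{lem:theta}, the characteristic function of $(x/\xi,\,2P(0,x)/\kappa_P\chi)$ under $\widehat\Pp_p$ tends to $(1+|k|^2-2i\theta)^{-1}$. This is the characteristic function of $(B_S,S)$. By Lemma \ref{lem:psi}, the differences between the coordinates of $\mathbf d_\xi(x)$ tend to zero in $L^2$. This proves Theorem \ref{thm:sub}(b).

For the corollary, the commute time identity \cite{LP} says that $\mathcal T$ is $2R(0,x)$ times the number of open edges of $C(0)$. This number lies between $|C(0)|-1$ and $\Omega|C(0)|$. Under $\widehat\Pp_p$, the ratio $|C(0)|/M$ has mean one, and it is tight away from zero by Lemma \ref{lem:three}(c). Finally $M\asymp\xi^4(\log\xi)^{-10/21}$. \qed

\subsection{Proof of Theorem \ref{thm:crit}}
We may assume that $\varphi$ is supported in the unit ball and that $F$ is Lipschitz. Fix a large $\mu$, and choose $t$ with $\xi_t=\mu r$. Put $\chi_*=\chi_t/\mu^2$. As $r\to\infty$, this is asymptotic to a multiple of $r^2(\log r)^{1/21}$ that does not depend on $\mu$.

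By Theorem \ref{thm:sub}(b), the sum in Theorem \ref{thm:crit}, taken at time $t$ and divided by $\chi_*$, converges to
\[
\frac12\int_{\mathbb R^6}\int_0^\infty\varphi(y)F(s,s,s)\,e^{-s/2\mu^2}(2\pi s)^{-3}e^{-|y|^2/2s}\,ds\,dy .
\]
Let $\mu\to\infty$ and substitute $s=|y|^2s'$. This gives a constant multiple of the integral in the theorem. It remains to prove the following two estimates, where $\kappa=\kappa_\dd(t)$:
\begin{gather}
\sum_{|x|\le r}(G_{t_c}-G_t)(x)\ls\mu^{-2}\chi_*+o(\chi_*),\label{eq:a}\\
\sum_{|x|\le r}\E\big[\min\{\dd_t(0,x)-\dd_{t_c}(0,x),\,\kappa\chi_*\};\ 0\lra x\text{ at time }t\big]=o(\kappa\chi_*^2).\label{eq:b}
\end{gather}
For $f\ge0$, let $\Psi(f)$ be the largest sum of $f$ over a ball of radius $r$. Then $\Psi(f)\ls r^6\int_{|k|\le1/r}|\hat f|$. Choose $t'$ with $\chi_{t'}=N^C\chi_t$, where $C$ is large.

On $[t,t']$ we use a deep window. There $\Psi(\bar G*\bar G)\ls\chi_*^2$, and $\int_t^{t'}\gamma\,dv\ls1/\chi_t$. So this interval contributes $O(\mu^{-2}\chi_*)+o(\chi_*)$ to \eqref{eq:a}.

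For \eqref{eq:b}, apply Lemma \ref{lem:rep}(ii) to $\min(\mathrm{dec}_\dd,\kappa\chi_*)$, and then use the majorant $\bar H$. Up to a tiny error, the rate of increase is $O(\gamma\kappa\chi_*\cdot V^2\mathcal I\cdot\chi_*^2)$. By \eqref{eq:small}, its integral is $o(\kappa\chi_*^2)$.

On $[t',t_c)$ crude bounds suffice. H\"older's inequality gives $\Psi(G*G)\ls r^4\nabla^{2/3}$. Summed over $|x|\le r$, new connections appear at rate at most $\Psi(G*G)$. By BK, edges that change a distance appear at rate at most $\nabla\Psi(G*G)$.

By Lemma \ref{lem:three}(a) and (H1), $\int_{t'}^{t_c}\nabla^2dv\le K/\chi_{t'}$. So the total of both rates is at most $Kr^4/\chi_{t'}$, which is $o(\chi_*)$ when $C$ is large. Almost surely no edge opens exactly at time $t_c$. This proves \eqref{eq:a} and \eqref{eq:b}, and with them the theorem. \qed

\end{document}
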